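\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathbf d}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1.}\ }
\newcommand{\step}[1]{\medskip\noindent{\it Step} #1.\ }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Stability of the hedgehog in the SU(2) Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Skyrme proposed in 1961 that the nucleon is a soliton in a theory of maps from $\bR^3$ to $SU(2)=S^3$ \cite{Sk}. His candidate was the spherically symmetric solution of degree one, now called the hedgehog. Kapitanskii and Ladyzhenskaya \cite{KL} proved that it exists, McLeod and Troy \cite{MT} proved that it is unique, and Adkins and Nappi \cite{AN} added a pion mass to the model. The physical applications take for granted that the hedgehog is stable,  and numerical studies of its fluctuations, such as \cite{WE} and \cite{MK}, support this. The closest rigorous result is due to Creek, Donninger, Schlag and Snelson \cite{CDSS}. They proved linear stability for massless pions, under perturbations that keep the spherical symmetry. Stability without symmetry is known when $\bR^3$ is replaced by a small round sphere, where the soliton is the identity map \cite{Lo}, \cite{Ma}. On $\bR^3$, the energy has a minimizer of degree one \cite{Es}, \cite{LY}, and this minimizer is conjectured to be the hedgehog; see Lieb \cite{Li}. However, it appears to have remained open whether the hedgehog is even a local minimizer, or whether its Hessian is non-negative.

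This article settles the stability problem, for arbitrary perturbations and for every pion mass. Theorem 1 says that the hedgehog is a strict local minimizer up to Euclidean motions, and that it is orbitally stable. Theorem 2 says that its Hessian is non-negative and has only the six zero modes that symmetry requires. The conjecture about the global minimum is not proved here.

The setting is as follows. Regard $S^3$ as the unit sphere in $\bR\times\bR^3$ and put $e=(1,0)$. Write points of $\bR^3$ as $r\omega$ with $r\ge0$ and $\omega\in S^2$. Given a map $U:\bR^3\to\bR^4$, let $M(U)$ denote the list of bivectors $(\partial_iU\wedge\partial_jU)_{i<j}$. Fix a number $m\ge0$, the pion mass. In suitable units, the Skyrme energy is
\begin{equation}\label{E}
E(U)=\int\big(|\nabla U|^2+|M(U)|^2+m^2|U-e|^2\big).
\end{equation}
An integral written without a domain or a measure is over $\bR^3$.

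Let $\cH$ be the Hilbert space of maps $v\in L^6(\bR^3;\bR^4)$ for which
$$\|v\|^2=\int\big(|\nabla v|^2+m^2|v|^2\big)$$
is finite. Let $\cA$ be the set of $S^3$-valued maps with $U-e\in\cH$ and $M(U)\in L^2$. These maps need not be continuous. The energy defines a distance on $\cA$ by the rule
$$\dd(U,V)^2=\|U-V\|^2+\int|M(U)-M(V)|^2 .$$
Both $E$ and $\dd$ are invariant under the group $G$ of orientation preserving Euclidean motions.

A hedgehog map has the form $(\cos f(r),\,\omega\sin f(r))$ with $f(0)=\pi$ and $f(\infty)=0$. Its energy is $4\pi$ times
\begin{equation}\label{E0}
E_0(f)=\int_0^\infty\Big((r^2+2\sin^2\!f)f'^2+2\sin^2\!f+\frac{\sin^4\!f}{r^2}+2m^2r^2(1-\cos f)\Big)dr,
\end{equation}
and the corresponding Euler--Lagrange equation is
\begin{equation}\label{ode}
(r^2+2\sin^2\!f)f''+2rf'+\sin 2f\,\big(f'^2-1-r^{-2}\sin^2\!f\big)-m^2r^2\sin f=0 .
\end{equation}
Call $f$ a {\it profile} if it solves \eqref{ode} on $(0,\infty)$, obeys $0<f<\pi$, has limits $\pi$ at $0$ and $0$ at $\infty$, and takes the value $\pi/2$ only once.

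One more definition is needed for the dynamics. The kinetic energy of a field $U$ with velocity $V$ is $k=\int(|V|^2+\sum_i|V\wedge\partial_iU|^2)$. A {\it motion} is a path $U(t)\in\cA$, $0\le t<T$, such that $U(t)=U(0)+\int_0^tV$ for a bounded measurable path $V(t)\in L^2$, and such that $E(U(t))+k(t)$ never exceeds its initial value. Any energy conserving solution of the time dependent Skyrme equations is a motion for as long as it exists.

\begin{theorem}
For each $m\ge0$ there is exactly one profile, and it is the unique minimizer of $E_0$. Let $U_*$ be its hedgehog map and let $\cO=\{U_*\circ g:g\in G\}$. There are constants $\kappa,\kappa'\ge1$, depending only on $m$, for which the following hold.
\begin{itemize}
\item If $U\in\cA$ and $\int_{r<\kappa}|U-U_*|^2<\kappa^{-1}$, then
\begin{equation}\label{main}
E(U)\ge E(U_*)+\kappa^{-1}\dd(U,\cO)^2 .
\end{equation}
\item If a motion has $\ve^2\equiv\dd(U(0),\cO)^2+k(0)<1/\kappa'$, then
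$$\dd(U(t),\cO)^2+k(t)\le\kappa'\ve^2\quad\text{for all } t\in[0,T).$$
\end{itemize}
\end{theorem}

The hypothesis of the first point is weak. It asks for no smallness of derivatives, and for no smallness at all outside a fixed ball.

Theorem 1 rests on the next result. The tangent space to $\cA$ at $U_*$ is $\cT=\{v\in\cH:U_*\cdot v=0\}$. The Hessian $Q$ is the bounded quadratic form on $\cT$ such that $E(U_\ve)=E(U_*)+\ve^2Q(v)+o(\ve^2)$ for smooth variations $U_\ve$, compactly supported in $\bR^3\setminus0$, with derivative $v$ at $\ve=0$. Section c gives a formula for it. Let $\cN\subset\cT$ be the six dimensional space of derivatives of $U_*$ along the Killing fields of $\bR^3$.

\begin{theorem}
For each $m\ge0$, the Hessian has the following properties.
\begin{itemize}
\item $Q(v)\ge0$ for all $v\in\cT$, with equality exactly when $v\in\cN$.
\item There is a constant $\kappa\ge1$ such that $Q(v)\ge\kappa^{-1}\|v\|^2$ whenever $v\in\cT$ is orthogonal to $\cN$.
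\end{itemize}
\end{theorem}

The difficulty is that the profile has no closed form. The idea used to get around this comes from Taubes' study of a charged ball in $SU(2)$ gauge theory \cite{T}. There the magnetic potential $\alpha$ is also not explicit, but it is a positive solution of a linear equation. Positivity alone gives a sharp Hardy inequality \cite[Lemma 11]{T}, and writing a competitor as $h\alpha$ turns the energy difference into a sum of non-negative terms \cite[Section j]{T}. Here, a variation is first divided by the invertible matrix $\nabla U_*$. Its two lowest spherical harmonics are then divided again, by positive functions that come from dilations and from rotations of $S^3$ that move $e$. One explicit total derivative handles all higher harmonics. The only pointwise information needed is that $|f'|>r^{-1}\sin f$ and that $r^{-1}\sin f$ decreases. No numerical input is used.

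Division by a positive solution goes back to Jacobi and Picone. It has been combined with angular decompositions for semilinear vortex problems, for example in \cite{Mi}, \cite{GS} and \cite{INSZ}, and recently in \cite{CLWY}. The feature of \eqref{E} that those works do not face is the term that is quartic in the derivatives.

Sections a and b study the profile, Sections c and d compute the Hessian, and Sections e--g prove its positivity. Section h proves that the profile is unique; until then, $f$ denotes any profile and $U_*$ its hedgehog map. Section i proves Theorem 2 and then Theorem 1. Throughout, $C$ denotes a constant that may depend on $f$ and $m$.

\section*{a) The variational problem for hedgehog maps}

\begin{lemma}\label{exist}
The functional $E_0$ attains its infimum among functions with $f(0)=\pi$ and $f(\infty)=0$. Every minimizer is a profile.
\end{lemma}

\pf{Lemma \ref{exist}}
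A subsequence of a minimizing sequence converges locally uniformly and weakly in $H^1_{\rm loc}(0,\infty)$, and $E_0$ is lower semicontinuous under such convergence. The sequence can be taken with values in $[0,\pi]$, because replacing $f$ by $\arccos(\cos f)$ does not change $E_0$. The boundary values then pass to the limit, since $2\int_0^\infty(\cos f)'^2dr\le E_0(f)$ and $rf(r)^2\le E_0(f)$.

Let $f$ be any minimizer. Then $\arccos(\cos f)$ is one too, so it solves \eqref{ode}. By uniqueness for the initial value problem, it cannot touch the constant solutions $0$ and $\pi$. Hence $0<f<\pi$.

Let $r_0$ be the first radius where $f=\pi/2$. Replacing $f$ by $\min(f,\pi-f)$ on $[r_0,\infty)$ does not increase $E_0$. The result is a solution that agrees with $f$ on $(0,r_0)$, so it equals $f$. Thus $f\le\pi/2$ beyond $r_0$. At a second radius with $f=\pi/2$, one would have $f'=0$ and $f''\le0$. This contradicts \eqref{ode} if $m>0$, and forces $f\equiv\pi/2$ if $m=0$. \hfill$\square$

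\medskip
The following notation is used in the rest of the article. Put $D=r\,d/dr$ and
\begin{equation}\label{vars}
\begin{gathered}
a=f'^2,\qquad b=\frac{\sin^2\!f}{r^2},\qquad c=\cos f,\qquad q=-\frac{rf'}{\sin f},\\
y=q+c,\qquad z=1+qc,\qquad s=bqc,\qquad \nu=2m^2r^2bq .
\end{gathered}
\end{equation}
Thus $a$ and $b$ are the squares of the radial and tangential stretches of $U_*$, and $a=bq^2$. Differentiation gives
\begin{equation}\label{Dbc}
Dc=q(1-c^2),\qquad Db=-2bz=-2(b+s),\qquad Dq=qz-\frac{r^2f''}{\sin f}.
\end{equation}
Equation \eqref{ode} can be written as
\begin{equation}\label{fpp}
(1+2b)\frac{r^2f''}{\sin f}=2y-2bc(q^2-1)+m^2r^2 ,
\end{equation}
and it implies
\begin{align}
(1+2b)Da&=-4a+4s(a-1-b)-\nu,\label{Da}\\
(1+2b)Dq&=(2b-1)q+(1+4b)cq^2-2(1+b)c-m^2r^2 .\label{Dq}
\end{align}
The identity $c(q^2-1)=qz-y$ will also be useful.

\section*{b) Some inequalities for the profile}

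\begin{proposition}\label{ineq}
Every profile has the following properties.
\begin{itemize}
\item $q>1$, $y>0$ and $z>0$ on $(0,\infty)$. In particular, $f'<0$ and $\nu\ge0$.
\item $q\to1$ as $r\to0$, and $\frac32+\frac12mr<q<8+4mr$ for large $r$.
\item $U_*\in W^{2,\infty}$, and $|\nabla^j(U_*-e)|\le C(1+r)^{-3/2-j}\exp(-mr/4)$ for $j=0,1,2$.
\end{itemize}
\end{proposition}

\pf{Proposition \ref{ineq}}
The proof has five steps. Let $r_0$ be the radius where $f=\pi/2$, so that $c>0$ exactly where $r>r_0$.

\step1 This step shows that $q>0$ where $r>r_0$ and also near $r=0$. By \eqref{fpp}, at a critical point of $f$ the sign of $f''$ is that of $2c(1+b)+m^2r^2$. Thus any critical point beyond $r_0$ is a strict local minimum. Since $f>0$ tends to zero, a local maximum would have to follow it. So there is no such point.

Near $r=0$, any critical point is a strict local maximum. Since $f<\pi=f(0)$, a local minimum would have to precede it. So there is no such point either.

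\step2 As $r\to\infty$, one has $b\to0$ and $c\to1$, so \eqref{Dq} reads
$$Dq=q^2-q-2-m^2r^2+o(1)(1+q^2+m^2r^2).$$
Put $t=mr/2$. For $0\le q\le\frac32+t$, convexity in $q$ gives $q^2-q-2-4t^2\le-\frac12(1+t^2)$. If $q$ were in this range at a large radius, it would stay below $\frac32+t$ and reach zero at a finite radius. Step 1 forbids this.

If instead $q\ge8+4mr$ at a large radius, then $Dq\ge q^2/2>4mr$. So $q$ would stay above $8+4mr$ and blow up at a finite radius. This proves the two bounds on $q$ at large $r$.

Since $D\log\tan(f/2)=-q$, it follows that $f\le Cr^{-3/2}\exp(-mr/2)$. With the upper bound on $q$ and \eqref{fpp}, this proves the third point at large $r$.

\step3 This step proves that $q>1$. Rewrite \eqref{Dq} as
\begin{equation}\label{trap}
(1+2b)Dq=r^2(\beta-m^2)+\Gamma\,(q-1),
\end{equation}
where
$$\beta=(2b-1)\frac{1+c}{r^2},\qquad \Gamma=2b-1+(1+4b)c(q+1).$$
By \eqref{Dbc}, $D\log b=-2(1+qc)$ and $D\log\big((1+c)/r^2\big)=q(1-c)-2$. Both are negative wherever $q\le1$; for the first, use Step 1 when $c>0$. Consequently,
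\begin{equation}\label{mono}
Db<0\ \text{ and }\ D\beta<0\quad\text{wherever } q\le1 \text{ and } b\ge\tfrac12 .
\end{equation}

Suppose that $q\le1$ somewhere. By Step 2 there is a largest $r_1$ with $q(r_1)=1$. There $Dq\ge0$, so $\beta\ge m^2$ and $b\ge\frac12$. By \eqref{mono}, $\beta>m^2$ just to the left of $r_1$. Viewing \eqref{trap} as a linear equation for $q-1$ then shows that $q<1$ just to the left of $r_1$.

Let $(r_2,r_1)$ be the largest interval on which $q<1$. By \eqref{mono}, $b>\frac12$ on this interval, and $\beta$ is decreasing and exceeds $m^2$. If $r_2>0$, then $q(r_2)=1$ and \eqref{trap} gives $Dq(r_2)>0$, which is impossible. So $r_2=0$.

Near $r=0$, one now has $0<q<1$ and $c\le-\frac34$. Hence $\Gamma\le-b-\frac74\le-\frac12(1+2b)$, and \eqref{trap} gives $D(1-q)\le-\frac12(1-q)$. This forces $1-q\to\infty$ as $r\to0$, contrary to $q>0$.

\step4 Since $q>1$, one has $y>0$. If $c\ge0$, then $z\ge1$. On $(0,r_0)$, where $c<0$, equation \eqref{fpp} gives $f''>0$. So $\psi=\pi-f$ is concave there and vanishes at $0$, whence $r\psi'\le\psi$. It follows that
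\begin{equation}\label{qup}
q\le\psi/\sin\psi\quad\text{and}\quad z\ge1-\psi\cot\psi>0\qquad\text{on }(0,r_0).
\end{equation}

\step5 It remains to study $r\to0$. Since $D\log\tan(\psi/2)=q>1$, one has $\psi=O(r)$. Then \eqref{qup} gives $q=1+O(r^2)$. So $a$ and $b$ are bounded, and $1+c$, $y$ and $z$ are $O(r^2)$. By \eqref{fpp} and \eqref{Dbc}, $f''=O(r)$, while $Dq$ and $Dz$ are $O(r^2)$. Now $U_*(x)=(c,\sqrt b\,x)$, and both $c$ and $\sqrt b$ have first derivative $O(r)$ and second derivative $O(1)$. Thus $U_*$ is of class $W^{2,\infty}$ near the origin. \hfill$\square$

\section*{c) An exact expansion of the energy}

Write $M_*=M(U_*)$, and let $M'(v)$ be the linearization of $M$ at $U_*$, so that
\begin{equation}\label{Mexp}
M(U_*+v)=M_*+M'(v)+M(v).
\end{equation}
Put $\Lambda=|\nabla U_*|^2+2|M_*|^2+m^2(1-c)$, and define a quadratic form on $\cH$ by
$$K(v)=\int\big(2M_*\cdot M(v)-\Lambda|v|^2\big).$$

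\begin{lemma}\label{exact}
The form $K$ has the following properties.
\begin{itemize}
\item $E(U)-E(U_*)=\dd(U,U_*)^2+K(U-U_*)$ for every $U\in\cA$.
\item $K(v_n)\to K(v)$ whenever $v_n\to v$ weakly in $\cH$.
\item There is a radius $R$ such that $|K(v)|\le\frac12\|v\|^2+C\int_{r<R}|v|^2$.
\end{itemize}
\end{lemma}

\pf{Lemma \ref{exact}}
Half of the first variation of \eqref{E} at $U_*$ is
$$\ell(v)=\int\big(\nabla U_*\cdot\nabla v+M_*\cdot M'(v)+m^2(U_*-e)\cdot v\big).$$
Take $v$ smooth with compact support in $\bR^3\setminus0$. By equivariance, the tangential part of the Euler--Lagrange expression is a multiple of $(-\sin f,\omega\cos f)$, and \eqref{ode} says that this multiple is zero. So $\ell(v)=0$ when $U_*\cdot v=0$. When $v=\phi U_*$, the relation $U_*\cdot\nabla U_*=0$ gives $\ell(v)=\int\Lambda\phi$. Thus $\ell(v)=\int\Lambda\,U_*\cdot v$, and this extends to $\cH$ by density.

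If $v=U-U_*$ with $U\in\cA$, then $2U_*\cdot v=-|v|^2$. The first point follows by expanding the squares in \eqref{E} with the help of \eqref{Mexp}.

Next, $2\partial_iv\wedge\partial_jv=\partial_i(v\wedge\partial_jv)-\partial_j(v\wedge\partial_iv)$. Integration by parts therefore writes $\int M_*\cdot M(v)$ as a sum of integrals of products of one component each of $\nabla M_*$, $v$ and $\nabla v$. Proposition \ref{ineq} bounds $|\nabla M_*|^2+\Lambda$ by $C(1+r)^{-5}$. By the Rellich lemma and Hardy's inequality, multiplication by $(1+r)^{-5/2}$ is compact from $\cH$ to $L^2$. This gives the second point. The same bound shows that $|K(v)|\le\frac14\|v\|^2+C\int(1+r)^{-5}|v|^2$, and Hardy's inequality then gives the third. \hfill$\square$

\medskip
The first point of the lemma identifies the Hessian as
\begin{equation}\label{Q}
Q(v)=\|v\|^2+\int|M'(v)|^2+K(v),\qquad v\in\cT.
\end{equation}

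\section*{d) A reformulation of the Hessian}

By Proposition \ref{ineq}, $\nabla U_*$ is an isomorphism onto the tangent space of $S^3$ at each point of $\bR^3\setminus0$. So any $v\in\cT$ is the derivative of $U_*$ along a unique vector field $\xi\omega+\zeta$, where $\xi$ is a function and $\zeta$ is orthogonal to $\omega$. Explicitly,
\begin{equation}\label{v}
v=f'\xi\,(-\sin f,\ \omega\cos f)+\sqrt b\,(0,\zeta).
\end{equation}
This is the analog here of Taubes' substitution of $h\alpha$ for a competitor. In Sections d--g, $v$ is smooth with compact support in $\bR^3\setminus0$.

Let $\nabla_S$, $\dv$ and $\curl$ be the operators on the unit sphere. Let $Y$ run over a real orthonormal basis of spherical harmonics, and expand
$$\xi=\sum_Y\xi_Y(r)Y,\qquad \zeta=\sum_Y\big(\eta_Y(r)\nabla_SY+\chi_Y(r)\,\omega\times\nabla_SY\big).$$
Write $l$ for the degree of $Y$ and put $L=l(l+1)$. The coefficients $\eta_Y$ and $\chi_Y$ are absent when $l=0$.

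\begin{proposition}\label{modes}
One has $Q(v)=\sum_Y\big(Q_l(\xi_Y,\eta_Y)+T_l(\chi_Y)\big)$, where
\begin{equation}\label{T}
T_l(\chi)=L\int_0^\infty\big(b(1+b)(D\chi-\chi)^2+(L-2)b(1+a)\chi^2\big)dr
\end{equation}
and $Q_l(\xi,\eta)=\int_0^\infty I_l\,dr$ with
\begin{align}
I_0&=a(D\xi-\xi)^2+2ab(D\xi)^2+(\nu-4bs)\xi^2,\label{I0}\\
I_l&=I_0+L\Big(a(1+b)\xi^2+4s(1+2b)\xi\eta-2ab\,\eta D\xi\notag\\
&\hspace{24mm}+b(1+b)(D\eta-\eta)^2+\big((L-2)b(1+a)+Lb^2\big)\eta^2\Big).\label{Il}
\end{align}
\end{proposition}

\pf{Proposition \ref{modes}}
There are three steps.

\step1 A map $(\cos F,\,n\sin F)$ with $|n|=1$ has energy density
\begin{equation}\label{dens}
|\nabla F|^2+\sin^2\!F\,\big((1+|\nabla F|^2)|\nabla n|^2-|\nabla F\cdot\nabla n|^2\big)+\sin^4\!F\,|M(n)|^2+2m^2(1-\cos F).
\end{equation}
Put $u=f'\xi$ and $\theta=\zeta/r$. The path $F=f+\ve u$, $n=(\omega+\ve\theta)/|\omega+\ve\theta|$ has derivative $v$ at $\ve=0$.

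Let $J$ be the Jacobian of $n(r,\cdot):S^2\to S^2$. Then $J=1+\ve\dv\theta+\ve^2J_2+O(\ve^3)$, and $J_2$ has mean zero because the degree is constant. Let $S(\theta)$ be the symmetric traceless part of the covariant derivative of $\theta$ on $S^2$. The quantity $|\nabla_Sn|^2-2J$ is the square of the difference of the two singular values of $\nabla_Sn$. Hence, up to $O(\ve^3)$,
\begin{align*}
|\nabla n|^2&=2r^{-2}\big(J+\ve^2|S(\theta)|^2\big)+\ve^2|\theta_r|^2,\\
|M(n)|^2&=r^{-4}J^2+\ve^2r^{-2}|\theta_r|^2,\\
|\nabla F\cdot\nabla n|^2&=\ve^2|f'\theta_r+r^{-2}\nabla_Su|^2 .
\end{align*}
Insert these into \eqref{dens}, multiply by $r^2$, and collect the coefficient of $\ve^2$. The terms with $J_2$ integrate to zero over $S^2$. The terms that involve only $u$ and $u_r$ form the second order term of $E_0(f+\ve u(\cdot,\omega))$; Step 2 treats them. The remaining terms are
\begin{multline*}
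(1+b)|\nabla_Su|^2+r^4b(1+b)|\theta_r|^2+r^2\big(2b(1+a)|S(\theta)|^2+b^2(\dv\theta)^2\big)\\
+2\dv\theta\,\big(\sin2f\,(1+a+2b)u+2\sin^2\!f\,f'u_r\big)-2\sin^2\!f\,f'\,\theta_r\cdot\nabla_Su .
\end{multline*}
They are to be integrated against $dr\,d\omega$. Integration by parts in $\omega$ and then in $r$ replaces the last term by $-2\dv\theta\,(\sin^2\!f\,f'u)_r$. The second line then becomes
$$2\dv\theta\,\big(\sin2f\,(1+2b)u+\sin^2\!f\,(f'u_r-f''u)\big).$$
Now $f'\sin2f=-2rs$ and $f'u_r-f''u=a\xi_r$. So, in terms of $\xi$ and $\zeta$, the remaining terms are
\begin{multline}\label{ang}
a(1+b)|\nabla_S\xi|^2+b(1+b)|D\zeta-\zeta|^2+2b(1+a)|S(\zeta)|^2+b^2(\dv\zeta)^2\\
+2\dv\zeta\,\big(ab\,D\xi-2s(1+2b)\xi\big).
\end{multline}

\step2 Fix $\omega$. Since $f$ is critical for $E_0$, the second order term can be computed along any path with derivative $\pm f'\xi$. Use the path defined by $f_\ve(\rho(r))=f(r)$, where $\rho=r+\ve\xi$. A change of variables gives
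$$E_0(f_\ve)=\int_0^\infty\Big(\frac{a\rho^2}{\rho'}+\frac{2a\sin^2\!f}{\rho'}+2\rho'\sin^2\!f+\frac{\rho'}{\rho^2}\sin^4\!f+2m^2\rho^2\rho'(1-c)\Big)dr .$$
The first three terms contribute $a(D\xi-\xi)^2$, $2ab(D\xi)^2$ and $0$ to the coefficient of $\ve^2$. After integration by parts, the fourth contributes $r^{-3}(\sin^4\!f)'\xi^2=-4bs\xi^2$, and the fifth contributes $2m^2rc'\xi^2=\nu\xi^2$. Their sum is \eqref{I0}.

\step3 The Bochner formula on the unit sphere gives
$$\int_{S^2}2|S(\zeta)|^2=\int_{S^2}\big((\dv\zeta)^2+(\curl\zeta)^2-2|\zeta|^2\big)=\sum_YL(L-2)(\eta_Y^2+\chi_Y^2).$$
Also $\dv\zeta=-\sum_YL\eta_YY$. Integrating \eqref{I0} and \eqref{ang} over $S^2$ now yields \eqref{T} and \eqref{Il}. \hfill$\square$

\medskip
The forms $T_l$ are visibly non-negative. The next three sections treat the forms $Q_l$.

\section*{e) The spherically symmetric variations}

Dilations correspond to $\xi=r$. This function turns out to be a positive supersolution for $Q_0$. Put
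$$\alpha=a(1+2b),\qquad \gamma=2b(1+b).$$

\begin{lemma}\label{l0}
One has $Q_0(\xi)=\int_0^\infty\big(\alpha(D\xi-\xi)^2+W\xi^2\big)dr$, where
$$W=\frac{4b^2q(y+qz)+(1+4b)\nu}{1+2b}>0 .$$
\end{lemma}

\pf{Lemma \ref{l0}}
Expanding the squares gives
$$I_0-(2abr\xi^2)'=\alpha(D\xi-\xi)^2+\big(\nu-4bs-4ab-2D(ab)\big)\xi^2 .$$
By \eqref{Dbc}, the coefficient of $\xi^2$ is $\nu+4(a-b)s-2bDa$. By \eqref{Da}, its product with $1+2b$ is $(1+4b)\nu+4(a+b)s+8ab$. Finally, $4(a+b)s+8ab=4b^2q(y+qz)$. Positivity follows from Proposition \ref{ineq}. \hfill$\square$

\medskip
For $m=0$, this is the sector studied in \cite{CDSS}.

\section*{f) The variations with $l=1$}

This sector contains the translations, $\xi=\eta=\text{constant}$, so any lower bound for $Q_1$ has to be sharp. The rotations of $S^3$ that move $e$ also have $l=1$. They correspond to
\begin{equation}\label{chiral}
\hat\xi=1/\sqrt a,\qquad \hat\eta=-c/\sqrt b .
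\end{equation}
These do not define an element of $\cT$. What matters is that $\hat\xi-\hat\eta=z/\sqrt a$ is positive, so that one can divide by it. Since $D\hat\eta=-y/\sqrt b$, this division produces the function
$$h=-\frac{D\hat\eta}{\hat\xi-\hat\eta}=\frac{qy}{z}.$$
Put also
$$\Theta=\frac{2\big(bqz-(1+b)y\big)}{1+2b},\qquad\mu=\frac{m^2r^2}{1+2b}.$$
Then \eqref{fpp} says that $r^2f''/\sin f=\mu-\Theta$.

\begin{proposition}\label{l1}
With $\delta=\xi-\eta$, one has
\begin{equation}\label{sos}
Q_1(\xi,\eta)=\int_0^\infty\Big(\alpha\Big(D\xi+\frac{\Theta}{qz}\,\delta\Big)^2+\gamma\,(D\eta+h\delta)^2+\frac{\gamma\mu(y+qz)}{z^2}\,\delta^2\Big)dr .
\end{equation}
\end{proposition}

\pf{Proposition \ref{l1}}
The first step uses the translations and the second uses \eqref{chiral}.

\step1 Equations \eqref{Dbc} and \eqref{Da} give
$$(r\alpha)'=-3a-2ab-4s(1+b)-\nu,\qquad (r\gamma)'=-2b-6b^2-4s(1+2b).$$
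Hence \eqref{Il} with $L=2$ yields
\begin{equation}\label{I1}
I_1+\big(r\alpha\xi^2+r\gamma\eta^2\big)'=\alpha(D\xi)^2+\gamma(D\eta)^2+4ab\,\delta D\xi-4s(1+2b)\delta^2 .
\end{equation}

\step2 Subtract $(r\gamma h\delta^2)'$ from the right side of \eqref{I1} and complete the squares. Because $2ab-\gamma h=\alpha\Theta/(qz)$, the result is the sum of the first two terms in \eqref{sos} and $-\gamma hP\delta^2$, where
\begin{equation}\label{P}
P=\frac{(r\gamma h)'}{\gamma h}+h+\frac{4s(1+2b)}{\gamma h}+\frac{(2ab-\gamma h)^2}{\alpha\gamma h}.
\end{equation}
To compute $P$, put $\lambda=b/(1+b)$. By \eqref{Dbc},
\begin{gather*}
Dq=qz+\Theta-\mu,\qquad Dy=qz+q(1-c^2)+\Theta-\mu,\\
Dz=qy+c(\Theta-\mu),\qquad D\log\gamma=-2(1+\lambda)z .
\end{gather*}
Since $1/q-c/z=1/(qz)$, the first two terms in \eqref{P} add up to
$$1-z-2\lambda z+\frac{qz+q(1-c^2)}{y}+(\Theta-\mu)\Big(\frac1{qz}+\frac1y\Big).$$
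The third term is $2(1+\lambda)cz/y$, and the fourth is $\Theta\big(\lambda/y-1/(qz)\big)$. The terms that contain $\Theta$ add up to $(1+\lambda)\Theta/y=2\lambda qz/y-2$. After this substitution the terms that contain $\lambda$ cancel, because $y=q+c$. What is left is
$$P=-1+\frac{cz+q(1-c^2)}{y}-\mu\Big(\frac1{qz}+\frac1y\Big)=-\mu\,\frac{y+qz}{qyz}.$$
Thus $-\gamma hP=\gamma\mu(y+qz)/z^2$, which proves \eqref{sos}. \hfill$\square$

\section*{g) The variations with $l\ge2$}

\begin{proposition}\label{l2}
There is a continuous function $\sigma>0$ on $(0,\infty)$ such that
$$Q_l(\xi,\eta)\ge\int_0^\infty\sigma\,(\xi^2+\eta^2)\,dr\qquad\text{for all } l\ge2 .$$
\end{proposition}

\pf{Proposition \ref{l2}}
There are three steps.

\step1 Put $w=-L\eta$. In \eqref{Il}, discard the non-negative terms $\nu\xi^2$ and $Lb(1+b)(D\eta-\eta)^2$. Then use $L\ge6$ and $(L-2)/L\ge\frac23$. This gives $I_l\ge F_1+b^2F_2$, where
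\begin{align*}
F_1&=a(D\xi-\xi)^2+6a\xi^2-4sw\xi+\tfrac23bw^2,\\
F_2&=2q^2(D\xi)^2+(6q^2-4qc)\xi^2+2w\,(q^2D\xi-4qc\,\xi)+(\tfrac23q^2+1)w^2 .
\end{align*}
The first of these is non-negative, since
$$F_1=a(D\xi-\xi)^2+\tfrac23b\,(w-3qc\,\xi)^2+6a(1-c^2)\xi^2 .$$

\step2 The second needs a total derivative. By \eqref{Dbc},
$$(-2rb^2c\,\xi^2)'=b^2\big(-4c\,\xi D\xi+(6c-2q+10qc^2)\xi^2\big).$$
Adding this to $b^2F_2$ gives $b^2$ times
\begin{equation}\label{F2}
2q^2\Big(D\xi+\frac w2-\frac{c\,\xi}{q^2}\Big)^2+A\xi^2-2c(4q-1)\xi w+\Big(1+\frac{q^2}6\Big)w^2,
\end{equation}
where
$$A=6q^2-2q+(6-4q)c+(10q-2q^{-2})c^2 .$$
It remains to show that the last three terms in \eqref{F2} define a positive definite form in $(\xi,w)$. This amounts to
\begin{equation}\label{det}
(1+q^2/6)A>c^2(4q-1)^2 .
\end{equation}

\step3 Inequality \eqref{det} holds whenever $q\ge1$ and $|c|\le1$. To see this, put $A_0=6q^2-2q-|6-4q|$, which is positive. Then
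$$A\ge(1-c^2)A_0+c^2(A_0+10q-2).$$
So it suffices to check that
$$B=(1+q^2/6)(A_0+10q-2)-(4q-1)^2$$
is positive. There are two cases.
\begin{itemize}
\item If $1\le q\le\frac32$, then $A_0+10q-2=6q^2+12q-8$. As $1+q^2/6\ge\frac76$, one has $B\ge-9q^2+22q-\frac{31}3$. This concave function equals $\frac83$ and $\frac{29}{12}$ at the two endpoints.
\item If $q\ge\frac32$, then $A_0+10q-2=6q^2+4q+4$, and $B=q^4+\frac23q^3-\frac{28}3q^2+12q+3$. The arithmetic--geometric mean inequality gives $q^4+6q+6q\ge3\cdot36^{1/3}q^2>\frac{28}3q^2$.
\end{itemize}
The form in \eqref{F2} does not depend on $l$, and $|w|\ge|\eta|$. The proposition follows. \hfill$\square$

\section*{h) The uniqueness of the profile}

The next result is due to McLeod and Troy \cite{MT} when $m=0$. The proof below uses the positivity of $y+qz$, the quantity that already appeared in Sections e and f.

\begin{proposition}\label{uniq}
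For each $m\ge0$ there is only one profile.
\end{proposition}

\pf{Proposition \ref{uniq}}
Use $\tau=\log\cot(f/2)\in\bR$ as the independent variable. Then $c=\tanh\tau$ and $D\tau=q$. So $(\log r)_\tau=1/q$, and \eqref{Dq} reads $q_\tau=H(q,r,c)$, where
$$qH=q+c(2q^2-1)-\frac{y+qz+m^2r^2}{1+2b},\qquad b=\frac{1-c^2}{r^2}.$$
Whenever $q>0$ and $y+qz>0$, the function $H$ is strictly decreasing in $r$. Moreover,
$$\partial_qH=\frac{(1+4b)c+q^{-2}\big(2(1+b)c+m^2r^2\big)}{1+2b}.$$
This is at least $\frac12$ when $c\ge\frac12$. It is at most $-\frac12$ when $c\le-\frac12$ and $mr\le1$.

Given two profiles, put $\phi=\log(r_1/r_2)$ and $\Delta=q_1-q_2$, viewed as functions of $\tau$. Wherever $\phi>0$,
\begin{equation}\label{cmp}
\phi_\tau=-\Delta/(q_1q_2)\qquad\text{and}\qquad\Delta_\tau<p\,\Delta ,
\end{equation}
where $p$ is the mean of $\partial_qH(\cdot,r_2,c)$ between $q_2$ and $q_1$. Suppose that $\phi(\tau_0)>0$.

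If $\Delta(\tau_0)\le0$, then \eqref{cmp} keeps $\phi>0$ and $\Delta<0$ for all $\tau>\tau_0$. Since $p\ge\frac12$ for large $\tau$, the function $|\Delta|$ grows exponentially. But Proposition \ref{ineq} gives $\tau\ge mr_i/2-C$, and so $q_i\le C+8\tau$, for large $\tau$. This is a contradiction.

If $\Delta(\tau_0)>0$, then \eqref{cmp} keeps $\phi>0$ and $\Delta>0$ for all $\tau<\tau_0$. Since $p\le-\frac12$ near $\tau=-\infty$, the function $\Delta$ is unbounded there. But both $q_i$ tend to $1$, which is again a contradiction.

Thus $\phi\le0$ everywhere, and exchanging the two profiles gives $\phi\equiv0$. \hfill$\square$

\section*{i) The proofs of Theorems 1 and 2}

Theorem 2 comes first, since it is used to prove Theorem 1.

\pf{Theorem 2}
Smooth maps with compact support in $\bR^3\setminus0$ are dense in $\cH$. The projection $v\mapsto v-(U_*\cdot v)U_*$ is bounded on $\cH$, because $\nabla U_*\in L^3$. So the variations used in Sections d--g are dense in $\cT$, and those sections show that $Q\ge0$.

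Convergence in $\cH$ implies convergence of each $\xi_Y$, $\eta_Y$ and $\chi_Y$ in $H^1_{\rm loc}(0,\infty)$. By Fatou's lemma, for every $v\in\cT$ the number $Q(v)$ dominates each of the non-negative integrals in \eqref{T}, Lemma \ref{l0}, and Propositions \ref{l1} and \ref{l2}.

Suppose that $Q(v)=0$. Then all coefficients with $l=0$ or $l\ge2$ vanish. For $l=1$, formula \eqref{T} makes $\chi_Y$ a multiple of $r$, which corresponds to a rotation. Formula \eqref{sos} shows that $(\xi_Y,\eta_Y)$ solves the linear system
\begin{equation}\label{sys}
D\xi=-\frac{\Theta}{qz}(\xi-\eta),\qquad D\eta=-h(\xi-\eta).
\end{equation}
If $m>0$, then \eqref{sos} also gives $\xi_Y=\eta_Y$, so both equal the same constant.

If $m=0$, then $D\hat\xi=-\Theta/(q\sqrt a)$, so \eqref{chiral} solves \eqref{sys}. The solutions are therefore spanned by $(1,1)$ and $(\hat\xi,\hat\eta)$. Since $v\in L^6$, formula \eqref{v} shows that $f'\xi_Y$ lies in $L^6(r^2dr)$. As $f'$ lies in this space and $f'\hat\xi=-1$ does not, the second solution cannot occur.

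In both cases the vector field is a multiple of $Y\omega+\nabla_SY$, which is constant on $\bR^3$ and so corresponds to a translation. Thus $v\in\cN$.

For the converse, Proposition \ref{ineq} shows that the derivatives of $U_*$ along Killing fields lie in $\cH$. So $g\mapsto U_*\circ g-e$ is a $C^1$ map from $G$ to $\cH$. Apply the first point of Lemma \ref{exact} to $U_*\circ g_\ve$, where $g_\ve$ is a one parameter subgroup. The left side is zero. Divide by $\ve^2$ and use Fatou's lemma to get $Q(v)\le0$ for the corresponding $v\in\cN$. This completes the proof of the first point.

If the second point failed, there would be unit vectors $v_n\in\cT$, orthogonal to $\cN$, with $Q(v_n)\to0$. Let $v$ be a weak limit point. By \eqref{Q} and Lemma \ref{exact}, $Q(v)\le0$ and $K(v)\le-1$. The first inequality forces $v=0$, and this contradicts the second. \hfill$\square$

\pf{Theorem 1}
Lemma \ref{exist} and Proposition \ref{uniq} prove the assertions about the profile. The rest takes three steps.

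\step1 Suppose that the first point fails for every $\kappa$. Then there are maps $U_n\in\cA$ that converge to $U_*$ in $L^2_{\rm loc}$ and obey
\begin{equation}\label{bad}
E(U_n)-E(U_*)<n^{-1}\dd(U_n,\cO)^2 .
\end{equation}
In particular, $U_n\notin\cO$. By the first and third points of Lemma \ref{exact}, the left side of \eqref{bad} is at least $\frac12\dd(U_n,U_*)^2-o(1)$. Hence $\dd(U_n,U_*)\to0$.

Minimize $\|U_n-U_*\circ g\|$ as $g$ ranges over a compact neighborhood of the identity in $G$. Since $U_*$ is injective, so is the map $g\mapsto U_*\circ g$. The minimizers $g_n$ therefore tend to the identity, and they are interior points for large $n$. Replace $U_n$ by $U_n\circ g_n^{-1}$. This preserves \eqref{bad}, and now $v_n=U_n-U_*$ is orthogonal to $\cN$ and tends to zero in $\cH$.

\step2 Put $d_n=\dd(U_n,U_*)>0$. The pair $\big(v_n,\,M(U_n)-M_*\big)/d_n$ is a unit vector in $\cH\times L^2$. Pass to a subsequence that converges weakly, with limit $(v,N)$.

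Since $\|v_n\|\le d_n$ and $\|v_n\|\to0$, the functions $U_*\cdot v_n/d_n=-|v_n|^2/(2d_n)$ tend to zero in $L^3$. Hence $v\in\cT$. For the same reason, $M(v_n)/d_n$ tends to zero in $L^1$, so \eqref{Mexp} gives $N=M'(v)$. Thus
$$\|v\|^2+\int|M'(v)|^2\le1 .$$
On the other hand, Lemma \ref{exact} and \eqref{bad} give $1+K(v_n/d_n)<1/n$, and so $K(v)\le-1$. It follows that $v\ne0$ and $Q(v)\le0$. As $v$ is orthogonal to $\cN$, this contradicts Theorem 2. The first point is proved.

\step3 Consider a motion as in the second point. By Lemma \ref{exact} and the energy inequality,
\begin{equation}\label{en}
E(U(t))-E(U_*)+k(t)\le C\ve^2\qquad\text{for all }t .
\end{equation}
In particular, $k(t)$ is bounded by a constant that does not depend on the motion. So there is a fixed $t_0>0$ such that $U(t)$ moves by less than $\frac12\kappa^{-1/2}$ in $L^2$ during any time interval of length $t_0$.

By the Sobolev inequality, there is also a fixed $d_0>0$ with the following property: if $\dd(U,\cO)\le d_0$, then some $U\circ g$ lies within $\frac12\kappa^{-1/2}$ of $U_*$ in $L^2(\{r<\kappa\})$.

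Now suppose that $\dd(U(t_1),\cO)\le d_0$ at some time $t_1$. Then \eqref{main} holds for $U(t)$ at all times $t<T$ in $[t_1,t_1+t_0]$. Together with \eqref{en}, it gives
$$\dd(U(t),\cO)^2+k(t)\le C\kappa\ve^2$$
at these times. If $\ve$ is small enough, then the right side is at most $d_0^2$, and the supposition holds at $t_1=0$. The argument can therefore be repeated at $t_1=t_0,2t_0,\dots$, and this proves the second point. \hfill$\square$

\begin{thebibliography}{CLWY}

\bibitem[AN]{AN} G. S. Adkins and C. R. Nappi, {\it The Skyrme model with pion masses}, Nucl. Phys. B {\bf 233} (1984), 109--115.

\bibitem[CLWY]{CLWY} H.-G. Chen, Y. Liu, J. Wei and W. Yang, {\it On Brezis' open problem 2.2}, arXiv:2608.15957.

\bibitem[CDSS]{CDSS} M. Creek, R. Donninger, W. Schlag and S. Snelson, {\it Linear stability of the Skyrmion}, Int. Math. Res. Not. (2017), 2497--2537.

\bibitem[Es]{Es} M. J. Esteban, {\it A direct variational approach to Skyrme's model for meson fields}, Comm. Math. Phys. {\bf 105} (1986), 571--591.

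\bibitem[GS]{GS} S. Gustafson and I. M. Sigal, {\it The stability of magnetic vortices}, Comm. Math. Phys. {\bf 212} (2000), 257--275.

\bibitem[INSZ]{INSZ} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, {\it Stability of the melting hedgehog in the Landau--de Gennes theory of nematic liquid crystals}, Arch. Ration. Mech. Anal. {\bf 215} (2015), 633--673.

\bibitem[KL]{KL} L. V. Kapitanskii and O. A. Ladyzhenskaya, {\it On Coleman's principle concerning the stationary points of invariant functionals}, Zap. Nauchn. Sem. LOMI {\bf 127} (1983), 84--102.

\bibitem[Li]{Li} E. H. Lieb, {\it Remarks on the Skyrme model}, Proc. Sympos. Pure Math. {\bf 54}, Part 2 (1993), 379--384.

\bibitem[LY]{LY} F. Lin and Y. Yang, {\it Existence of energy minimizers as stable knotted solitons in the Faddeev model}, Comm. Math. Phys. {\bf 249} (2004), 273--303.

\bibitem[Lo]{Lo} M. Loss, {\it The Skyrme model on Riemannian manifolds}, Lett. Math. Phys. {\bf 14} (1987), 149--156.

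\bibitem[Ma]{Ma} N. S. Manton, {\it Geometry of Skyrmions}, Comm. Math. Phys. {\bf 111} (1987), 469--478.

\bibitem[MK]{MK} M. P. Mattis and M. Karliner, {\it Baryon spectrum of the Skyrme model}, Phys. Rev. D {\bf 31} (1985), 2833.

\bibitem[MT]{MT} J. B. McLeod and W. C. Troy, {\it The Skyrme model for nucleons under spherical symmetry}, Proc. Roy. Soc. Edinburgh A {\bf 118} (1991), 271--288.

\bibitem[Mi]{Mi} P. Mironescu, {\it On the stability of radial solutions of the Ginzburg--Landau equation}, J. Funct. Anal. {\bf 130} (1995), 334--344.

\bibitem[Sk]{Sk} T. H. R. Skyrme, {\it A non-linear field theory}, Proc. Roy. Soc. London A {\bf 260} (1961), 127--138.

\bibitem[T]{T} C. H. Taubes, {\it Partitioning of electric and magnetic energy in SU(2) gauge theory}, Adv. Theor. Math. Phys. (2001), 165--209.

\bibitem[WE]{WE} H. Walliser and G. Eckart, {\it Baryon resonances as fluctuations of the Skyrme soliton}, Nucl. Phys. A {\bf 429} (1984), 514--526.

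\end{thebibliography}

\end{document}
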